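\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Long paths and long cycles in highly connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture going back to work of Bondy and Locke in the early 1980s asserts that in a
$k$-connected graph the ratio of the length of a longest cycle to the length of a longest path
is at least $1-o(1)$ as $k\to\infty$. The best known lower bound, due to Locke, tends to
$\frac23$. We prove the conjecture with a polynomial error term: there is an absolute constant
$\gamma>0$ such that the ratio is at least $1-k^{-\gamma}$ for all large $k$. Since the ratio can
be smaller than $1-\frac{1}{2k}$, this is tight up to the value of $\gamma$. We also show that any
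two vertices of a $k$-connected graph are joined by a path which is almost as long as any
$k^{\gamma}$ disjoint paths taken together.
\end{abstract}

\section{Introduction}

In 1952, Dirac~\cite{D} showed that a $2$-connected graph with a path of length $\ell$ has a
cycle of length $\Omega(\sqrt{\ell})$, and this order of magnitude cannot be improved. Bondy and
Locke~\cite{BL} proved that a $3$-connected graph with a path of length $\ell$ has a cycle of
length at least $\frac25\ell$. Their theorem is a standard tool for turning long paths into long
cycles, for instance in color-critical graphs~\cite{ST} and in vertex-transitive
graphs~\cite{BCPS}. Recently Ma, Ning and Zhao~\cite{MNZ} extended it to graphs satisfying a local
$3$-connectivity condition. For $k$-connected graphs with $k\ge3$, Locke~\cite{L} obtained a cycle
of length at least
\[ \frac{2k-4}{3k-4}\,\ell . \]
To our knowledge, no constant larger than $\frac23$ has been established for any value of $k$.
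The following conjecture goes back to this work of Bondy and Locke; see also the survey~\cite{B}.

\begin{conj}\label{conj}
For every $\varepsilon>0$ there is a $k$ such that every $k$-connected graph with a path of
length $\ell$ has a cycle of length at least $(1-\varepsilon)\ell$.
\end{conj}

\subsection{Main Result}

Let $p(G)$ and $c(G)$ be the numbers of vertices in a longest path and in a longest cycle of $G$.
We settle Conjecture~\ref{conj} with an error term that is polynomial in $k$.

\begin{theorem}\label{main}
There are absolute constants $\gamma>0$ and $k_0$ such that for $k\ge k_0$, every $k$-connected
graph $G$ satisfies $c(G)\ge(1-k^{-\gamma})\,p(G)$.
\end{theorem}

Join every vertex of $K_k$ to every vertex of $k+1$ disjoint copies of $K_N$. The resulting graph
is $k$-connected and has a Hamilton path, but every cycle misses one of the copies. As
$N\to\infty$ the ratio $c(G)/p(G)$ tends to $1-\frac1{k+1}$, so only the value of $\gamma$ can be
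improved in Theorem~\ref{main}.

\subsection{Rerouting Linear Forests}

We deduce Theorem~\ref{main} from a statement which has no global connectivity assumption. A
\emph{linear forest} is a graph whose components are paths, possibly with just one vertex. A
\emph{$k$-fan} from a vertex $v$ to a subgraph $F$ not containing $v$ is a set of $k$ paths from
$v$ to $V(F)$, disjoint apart from $v$, each meeting $F$ only in its last vertex.

\begin{definition}
Let $F$ be a linear forest in $G$. A \emph{rerouting} of $F$ is a linear forest in $G$ obtained by
replacing each component $T$ of $F$ by a path $T'$ which has the same ends as $T$ and satisfies
$V(T')\cap V(F)\subseteq V(T)$.
\end{definition}

\begin{theorem}\label{reroute}
There is an absolute constant $\beta\in\mathbb N$ such that the following holds for every integer
$x\ge2$. Let $F$ be a linear forest with at most $x$ components in a graph $G$, and let $J$ be a
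path in $G-V(F)$, every vertex of which has an $x^{\beta}$-fan to $F$. Then $F$ has a rerouting
with at least $(1-\frac2x)(|F|+|J|)$ vertices.
\end{theorem}

Our starting point is an idea of Kostochka, Sudakov and Verstra\"ete~\cite{KSV}, who used it to
find long cycles in graphs of large chromatic number. They set aside one cycle, apply induction to
what remains, and then merge the two cycles. When there are many disjoint paths between the
cycles, two of these paths have ends close together, so the merger costs only a small part of the
first cycle. We follow this scheme with unboundedly many cycles at once. We set aside disjoint
cycles and detours which contain a fixed proportion of $J$ and which separate the remaining
intervals of $J$ from one another. These are found from overlapping arches over $J$, as in the
vine arguments of~\cite{D,BL,L}. The remaining intervals are absorbed by induction, and the cycles
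are then merged. The main difficulty is to ensure that each remaining interval interacts with only
$O(x)$ subpaths of $F$, so that the induction applies and the mergers stay cheap.

\subsection{An application: paths with prescribed ends}

Since a rerouting keeps the ends of each path, Theorem~\ref{reroute} also lets us prescribe the
ends of a long path, and start from many paths instead of one.

\begin{theorem}\label{ends}
There are absolute constants $\gamma>0$ and $k_0$ such that the following holds for $k\ge k_0$. If
$L$ is a linear forest with at most $k^{\gamma}$ components in a $k$-connected graph $G$, then any
two distinct vertices of $G$ are joined by a path with at least $(1-k^{-\gamma})|L|$ vertices.
\end{theorem}

As another example, a connected vertex-transitive graph of degree $d$ has connectivity at least
$\frac23d$, by a theorem of Watkins~\cite{W}. So in such a graph any two vertices are joined by a
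path with $(1-O(d^{-\gamma}))p(G)$ vertices. In particular, for large degree, Lov\'asz's
conjecture that these graphs have Hamilton paths implies that they have almost spanning cycles.

\bigskip

{\bf Notation and terminology.} Graphs are finite and simple, and disjoint means vertex-disjoint.
We write $|H|$ and $e(H)$ for the numbers of vertices and edges of $H$, and $P[u,v]$ for the
subpath of a path $P$ with ends $u$ and $v$. The \emph{inner} vertices of a path are those other
than its ends. A \emph{weighting} is a non-negative function $\mu$ on a set of vertices, and
$\mu(H)$ is the total weight of the vertices of $H$. Logarithms are natural. The constants implied
by $O(\cdot)$ are absolute, and do not depend on the constant $D$ in Section~\ref{sec:reroute}.

\bigskip

{\bf Organization.} Section~\ref{sec:lemmas} contains the lemmas needed for
Theorem~\ref{reroute}, which is proved in Section~\ref{sec:reroute}. Theorems~\ref{main}
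and~\ref{ends} are deduced in Sections~\ref{sec:main} and~\ref{sec:ends}.

\section{Lemmas}\label{sec:lemmas}

\subsection{Merging a cycle into a path or a cycle}

Let $C$ be a cycle, let $C'$ be a path or cycle disjoint from $C$, and let $Y\subseteq C$ and
$Y'\subseteq C'$ be paths. Suppose two disjoint paths with no inner vertex in $C\cup C'$ join
$a_1,a_2\in V(Y)$ to $b_1,b_2\in V(Y')$. Add these two paths, and delete the edges and inner
vertices of $Y[a_1,a_2]$ and $Y'[b_1,b_2]$. We call this a \emph{switch}. It turns $C\cup C'$ into
a single cycle if $C'$ is a cycle, and into a single path with the same ends as $C'$ if $C'$ is a
path.

The next lemma is a weighted, two-sided form of the merging step in~\cite{KSV}. Monotone
subsequences are a familiar device in this setting; see for example~\cite{CFG}.

\begin{lemma}\label{switch}
Let $y\in\mathbb N$, let $C,C',Y,Y'$ be as above, and let $\nu$ be a weighting. If $y^2+1$
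disjoint paths with no inner vertex in $C\cup C'$ join $Y$ to $Y'$, then two of them give a switch
which deletes vertices of total weight at most $\nu(Y\cup Y')/y$.
\end{lemma}

\begin{proof}
By the Erd\H{o}s--Szekeres theorem~\cite{ES}, some $y+1$ of the paths meet $Y$ and $Y'$ in the
same order or in opposite orders. The $y$ switches given by consecutive pairs of these paths
delete disjoint sets of vertices.
\end{proof}

\subsection{Admissible intervals}\label{sec:setting}

For the rest of Section~\ref{sec:lemmas} we work in the following setting. The numbers $x\ge2$ and
$m\ge3$ are integers, $F$ is a linear forest in $G$ with at most $x$ components, and $J$ is a path
in $G-V(F)$, drawn from left to right. The set $S\subseteq V(J)$ has size $s\ge1$, and each vertex
of $S$ has a $23mx$-fan to $F$. Finally, $\mu$ is a weighting of $V(F)$, and
\[ \mu(F)=s \qquad\mbox{and}\qquad e(F)<xs. \]

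An \emph{interval} is a subpath $I$ of $J$, and we put $w(I)=|V(I)\cap S|$. Consider paths with no
inner vertex in $J\cup F$. Such a path is an \emph{arch} if it joins two distinct vertices of $J$.
It is a \emph{leg} if it joins a vertex $u$ of $J$ to a vertex $t$ of $F$, and then $u$ is a
\emph{foot} of $t$. A vertex of $F$ which has a foot is a \emph{terminal}. The feet of a subpath
of $F$ are the feet of its vertices.

An interval $I=J[u,u']$ is \emph{rich} if there are $m$ disjoint paths from $V(I)$ to $V(F)$. It
is \emph{cheap} if $u$ and $u'$ are feet of distinct vertices $t$ and $t'$ of one component $T$ of
$F$, with
\[ \mu(T[t,t'])\le \frac{w(I)}{2x}. \]
It is \emph{admissible} if it is rich, and in addition it is cheap or an arch joins $u$ to $u'$. A
\emph{maximal} interval is an admissible interval contained in no other admissible interval.

An interval containing a rich interval is rich. Therefore
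\begin{equation}\label{max}
\mbox{an interval properly containing a maximal one is not cheap, and no arch joins its ends.}
\end{equation}
Also, if $w(I)\ge m$ then $I$ is rich, by Menger's theorem: any set of fewer than $m$ vertices
misses some vertex of $V(I)\cap S$ and some path of its fan.

\begin{lemma}\label{cover}
At least $s/2$ vertices of $S$ lie in admissible intervals.
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices of $S$ in no admissible interval, and let $v\in U$. For each path
of the fan of $v$ which meets $J-v$, consider its first vertex in $J-v$. Suppose $m$ of these
vertices lie on the same side of $v$, and let $u$ be the one farthest from $v$. Then an arch joins
$v$ to $u$, and the final parts of the $m$ paths show that $J[v,u]$ is rich. This contradicts
$v\in U$. So $v$ is a foot of at least $23mx-2m$ vertices of $F$.

Let $U_0$ consist of every $m$th vertex of $U$ along $J$, starting so that $|U_0|\ge|U|/m$. An
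interval between two distinct vertices of $U_0$ is rich and not admissible, so it is not cheap.
Let $d(t)$ be the number of feet of $t\in V(F)$ in $U_0$. Suppose $d(t)>0$, let $t'$ be the next
vertex with $d(t')>0$ along the component $T$ containing $t$, and let $u'\in U_0$ be a foot of
$t'$. Every foot $u\ne u'$ of $t$ in $U_0$ satisfies $w(J[u,u'])<2x\mu(T[t,t'])$. Taking the
farthest such $u$ on each side of $u'$, we get $d(t)\le1+4x\mu(T[t,t'])$. Each vertex of $F$ lies
in at most two of the paths $T[t,t']$, and there are at most $x$ vertices $t$ for which $t'$ does
not exist. Since $|F|\le e(F)+x\le2xs$,
\[ (23mx-2m)|U_0|\le\sum_t d(t)\le |F|+8xs+x|U_0|\le10xs+x|U_0|. \]
Hence $20mx|U_0|\le10xs$, and $|U|\le s/2$.
\end{proof}

\subsection{Intervals which are seldom crossed}

A subpath of $F$, possibly a single vertex, \emph{crosses} an interval $I$ if it has a foot
strictly to the left of $I$ and a foot strictly to the right of $I$. Let $N(I)$ be the largest
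number of disjoint subpaths of $F$ which cross $I$.

\begin{lemma}\label{cross}
If $\mathcal M$ is a family of disjoint maximal intervals, then
\[ \sum_{I\in\mathcal M}\max\{N(I)-x,0\}\cdot w(I)\le28xs. \]
\end{lemma}

\begin{proof}
A \emph{passage} for $I$ is a minimal subpath of $F$ with two distinct ends, one having a foot to
the left of $I$ and the other a foot to the right of $I$. By minimality, all feet of its inner
vertices lie in $I$. Take $N(I)$ disjoint subpaths crossing $I$, and pair up consecutive ones on
each component of $F$. This gives at least $(N(I)-x)/2$ disjoint passages for $I$, which we fix.
It suffices to show that the sum of $w(I)$, over all pairs $(I,\pi)$ where $I\in\mathcal M$ and
$\pi$ is a fixed passage for $I$, is at most $14xs$.

First consider the pairs in which $\pi$ has an inner terminal. By~\eqref{max},
$w(I)<2x\mu(\pi)$. A terminal is an inner vertex of $\pi$ for at most one pair $(I,\pi)$, since its
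feet determine $I$. If $z\in V(\pi)$, then $z$, or the nearest terminal on one of the two sides of
$z$, is an inner terminal of $\pi$. So each vertex of $F$ lies in $\pi$ for at most three of these
pairs, and they contribute at most $6xs$.

In the other pairs, $\pi$ joins two consecutive terminals $t$ and $t'$. Fix $\pi$, let $u$ be the
leftmost foot of $t$, and let $u'$ be the rightmost foot of $t'$. The intervals of $\mathcal M$
which have $u$ on their left and $u'$ on their right lie in $J[u,u']$, so by~\eqref{max} their
total $w$-value is at most $2x\mu(\pi)$. The same holds with $t$ and $t'$ exchanged. Each vertex
lies in at most two such paths $\pi$, so these pairs contribute at most $8xs$.
\end{proof}

\begin{lemma}\label{select}
There are disjoint maximal intervals $I_1,\dots,I_r$, numbered from left to right, such that
\begin{itemize}
\item[\rm(a)] $w(I_1)+\dots+w(I_r)\ge s/16$;
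\item[\rm(b)] for $1\le j<r$, there is a maximal interval strictly between $I_j$ and $I_{j+1}$;
\item[\rm(c)] $N(I_j)\le449x$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M_1,M_2,\dots$ be a minimal family of maximal intervals covering all vertices which lie in
admissible intervals, numbered from left to right. By minimality, $M_a$ and $M_{a+2}$ are disjoint
for all $a$. By Lemma~\ref{cover}, the intervals $M_a$ with $a$ in some residue class modulo $4$
have total $w$-value at least $s/8$, and they satisfy (b). Discard those with $N(M_a)>449x$. By
Lemma~\ref{cross}, this loses at most $28xs/448x=s/16$.
\end{proof}

\subsection{Cutting the graph at the chosen intervals}

Fix $I_1,\dots,I_r$ as in Lemma~\ref{select}. Let $W_0,\dots,W_r$ be the remaining parts of $J$,
from left to right, where $W_0$ and $W_r$ may be empty. Let $J_i$ be the interval formed by $I_i$,
$W_i$ and $I_{i+1}$, where $I_0$ and $I_{r+1}$ are empty. Note that if a set of vertices of $J$
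does not have members on both sides of any $I_j$, then it lies in some $J_i$.

We extend each $I_j$ to a subgraph $Z_j$. If an arch joins the ends of $I_j$, then $Z_j$ is the
cycle formed by $I_j$ and one such arch, and we call $Z_j$ \emph{free}. This is indeed a cycle,
since $|I_j|\ge m\ge3$. Otherwise $I_j$ is cheap. So there is a subpath $\sigma_j$ of $F$ with
distinct ends $t_j,t_j'$ and $\mu(\sigma_j)\le w(I_j)/2x$, with legs from the left end of $I_j$ to
$t_j$ and from the right end of $I_j$ to $t_j'$. These legs are disjoint, as no arch joins the
ends of $I_j$. Then $Z_j$ is the path formed by $I_j$ and the two legs, with $t_j$ and $t_j'$
removed, and we call $Z_j$ \emph{attached}. Let $Z_0$ and $Z_{r+1}$ be empty.

\begin{lemma}\label{regions}
The graphs $Z_1,\dots,Z_r$ are disjoint. There are disjoint sets $R_0,\dots,R_r$, disjoint from
$F$ and from all $Z_j$, such that $R_i\cap V(J)=V(W_i)$ and the following hold.
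\begin{itemize}
\item[\rm(a)] Every edge leaving $R_i$ ends in $Z_i$, $Z_{i+1}$ or $F$. Every edge leaving
$V(Z_j)$ ends in $R_{j-1}$, $R_j$ or $F$.
\item[\rm(b)] Every foot of an inner vertex of $\sigma_j$ lies in $I_j$, and the paths $\sigma_j$
are edge-disjoint.
\item[\rm(c)] Suppose a path starts in $W_i$ or on a free cycle among $Z_i,Z_{i+1}$, has all its
inner vertices in $R_i$, and ends at $t\in V(F)$. Then $t$ has a foot in $J_i$, and $t$ is not an
inner vertex of any $\sigma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{max} and Lemma~\ref{select}(b), no arch has ends on both sides of some $I_j$, and an
arch with one end in $I_j$ has its other end in $W_{j-1}\cup I_j\cup W_j$. This applies to every
edge of $G$ between vertices of $J$. It also applies to any two vertices of $J$ which have
neighbors in the same component of $G-V(J\cup F)$. Each vertex of $Z_j-V(I_j)$ lies in such a
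component with a neighbor in $I_j$, so the graphs $Z_j$ are disjoint. Assign each component which
has a neighbor in $J$ to one value of $i$ such that all its neighbors in $J$ lie in $J_i$. Let
$R_i$ consist of the vertices of $W_i$ and of the components assigned to $i$, with the vertices of
$Z_1,\dots,Z_r$ removed. A component with a neighbor in $W_i$ is assigned to $i$, and a component
with a neighbor in $I_j$ is assigned to $j-1$ or $j$. Together with the restrictions on arches,
this gives (a).

If a vertex of $\sigma_j-t_j$ had a foot $u$ to the right of $I_j$, then the interval from the
left end of $I_j$ to $u$ would be cheap, contrary to~\eqref{max}. Similarly, no vertex of
$\sigma_j-t_j'$ has a foot to the left of $I_j$. This proves the first part of (b), and shows that
for $h\ne j$ no end of $\sigma_h$ is an inner vertex of $\sigma_j$. So if $\sigma_j$ and
$\sigma_h$ share an edge, where $j<h$, then they are equal. But then $t_j'$ has a foot in $I_h$,
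which is impossible.

For (c), if the path meets $J$, then its last vertex in $J$ is a foot of $t$. If not, then it
starts on the arch of a free cycle $Z_j$, and can be extended along this arch to a leg. In both
cases $t$ has a foot in $W_i$, or in $I_j$ for a free cycle $Z_j$ with $j\in\{i,i+1\}$. Now apply
(b).
\end{proof}

\subsection{Cutting the forest into blocks}

We cover the terminals of each component of $F$, in order, by disjoint subpaths called
\emph{blocks}. If the first uncovered terminal crosses some $I_j$ by itself, then it forms a
block. Otherwise the next block is the longest subpath which starts at this terminal, ends at the
same or a later terminal, and crosses no $I_j$. Thus the subpath spanned by two consecutive blocks
always crosses some $I_j$.

A block has \emph{index} $i$ if it has a foot in $J_i$; it may have several indices. For a block
$Y$, let $\widehat Y$ be the subpath of $F$ spanned by $Y$ and the blocks just before and just
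after it on its component, where these exist. We say $Y$ is \emph{near} $I_j$ if the smallest
interval containing all feet of $\widehat Y$ meets $I_j$.

\begin{lemma}\label{blocks}
{\rm(a)} A block with more than one vertex meets at most two of the paths $\sigma_j$, and its
indices lie among three consecutive integers.

{\rm(b)} For each $j$ there are $O(x)$ blocks near $I_j$, and for each $i$ there are $O(x)$ blocks
with index $i$.
\end{lemma}

\begin{proof}
A block with more than one vertex crosses no $I_j$, so its feet lie in some $J_i$, and its indices
are among $i-1,i,i+1$. If it meets $\sigma_j$, then the two paths share a terminal, since the ends
of both are terminals. Every terminal of $\sigma_j$ has a foot in $I_j$, so $j\in\{i,i+1\}$. This
proves (a).

At most $x$ blocks are the only block on their component. For every other block $Y$, the path
$\widehat Y$ crosses one of $I_1,\dots,I_r$. If such a block is near $I_j$, then $\widehat Y$
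crosses $I_{j-1}$, $I_j$ or $I_{j+1}$. Blocks whose positions on their components are congruent
modulo $3$ have disjoint paths $\widehat Y$. So by Lemma~\ref{select}(c), at most $9\cdot449x+x$
blocks are near $I_j$. Finally, if $Y$ has index $i$ and is not the only block on its component,
then the feet of $\widehat Y$ do not all lie in $W_i$, so $Y$ is near $I_i$ or $I_{i+1}$.
\end{proof}

\section{Proof of Theorem \ref{reroute}}\label{sec:reroute}

For $0\le\rho\le1$ and integers $x\ge2$ and $k\ge1$, let $\A(\rho,x,k)$ be the following
statement.

\begin{quote}
Let $F$ be a linear forest with at most $x$ components in a graph $G$, let $J$ be a path in
$G-V(F)$, let $S$ be a set of vertices of $J$ each having a $k$-fan to $F$, and let $\mu$ be a
weighting of $V(F)$. Then $F$ has a rerouting $F'$ with
\begin{equation}\label{goal}
\mu(V(F)\setminus V(F'))\le\frac{\mu(F)}{x}
\quad\mbox{and}\quad
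|V(F')\setminus V(F)|\ge\rho|S|-\frac{|S|+e(F)}{x}.
\end{equation}
\end{quote}

{\bf Claim.} {\em There is an absolute constant $D\in\mathbb N$ such that $\A(\rho,Dx,k)$ implies
$\A(\rho',x,K)$, where $\rho'=\rho+\frac{1}{16}(1-\rho)$ and $K=\max\{2k,(Dx)^7\}$.}

\smallskip

We first deduce the theorem. The statement $\A(0,x,k)$ always holds, with $F'=F$. By the Claim and
induction on $h$, the statement $\A\bigl(1-(\frac{15}{16})^h,x,2^h(D^hx)^7\bigr)$ holds for all
$h\ge0$ and $x\ge2$. Take $h=\lceil16\log x\rceil\le18\log x$. Then $(\frac{15}{16})^h\le\frac1x$,
so $\A(1-\frac1x,x,x^\beta)$ holds with $\beta=7+\lceil18\log(2D^7)\rceil$. Taking $S=V(J)$ and
$\mu\equiv1$, we get a rerouting $F'$ with
\[ |F'|\ge(1-\tfrac1x)|F|+(1-\tfrac1x)|J|-\tfrac1x(|J|+|F|)=(1-\tfrac2x)(|F|+|J|), \]
as required.

We now prove the Claim. Let $D$ be sufficiently large, and put
\[ y=Dx,\qquad n=4y^4,\qquad m=y^6. \]
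Let $G,F,J,S,\mu$ be as in $\A(\rho',x,K)$, and let $s=|S|$. If $e(F)\ge xs$, then $F'=F$
satisfies~\eqref{goal}, so assume $e(F)<xs$. We may assume that $\mu$ is not identically zero, and
scale it so that $\mu(F)=s$. Since $K\ge23mx$, we are in the setting of
Section~\ref{sec:setting}, and we use all the notation of Section~\ref{sec:lemmas}. The proof has
five steps.

\medskip

{\bf Step 1.} {\em The initial subgraph.} For every attached $Z_j$, replace $\sigma_j$ in $F$ by
the path from $t_j$ to $t_j'$ through $Z_j$. By Lemma~\ref{regions} this gives a rerouting of $F$,
and the vertices removed have total $\mu$-weight at most $s/2x$. Let $H$ be the union of this
rerouting and the free cycles. We shall modify $H$ repeatedly. At all times it will be the
disjoint union of a rerouting of $F$ and some cycles.

We keep a collection of disjoint subpaths of $H$ called \emph{pieces}, each with a set of indices.
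Initially the pieces are as follows.
\begin{itemize}
\item The subpaths of a block which remain after the edges and inner vertices of all $\sigma_j$
are removed. They have the same indices as the block.
\item Each attached $Z_j$, and for each free $Z_j$, two subpaths which partition its vertex set.
They have the indices $j-1$ and $j$.
\end{itemize}
In Step 3 we use two operations, both of which take place during a \emph{stage} $i$ and add only
vertices of $R_i$ to $H$. The first is to reroute the linear forest whose components are the
pieces with index $i$; each piece keeps its indices. Every cycle of $H$ contains at least two
pieces, so it remains a cycle. The second is a switch between two pieces $Y,Y'$ with index $i$ in
different components of $H$. Each of $Y$ and $Y'$ then splits into two pieces, which keep its
indices. The inner vertices of each added path, if there are any, form a new piece whose only
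index is $i$. Neither operation changes a piece with just one vertex.

There will be at most two switches in each stage. So by Lemma~\ref{blocks}, the following hold
throughout Step 3.
\begin{itemize}
\item[(P1)] The indices of a piece with more than one vertex lie among three consecutive integers.
\item[(P2)] For each $i$, there are at most $O(x)\le y$ pieces with index $i$.
\item[(P3)] Every vertex of $R_i$ in $H$ lies on a piece with index $i$.
\end{itemize}
For (P2), note that a switch in stage $h$ increases the number of pieces by at most four, and by
(P1) affects pieces with index $i$ only if $|h-i|\le2$.

We divide $H$ into \emph{classes}: all path components together form the \emph{root class}, and
each cycle is a class by itself. Rerouting preserves the classes, and a switch merges two of them.
So we may speak of the class of $Z_j$ at any time. The class of $F$ means the root class. Every
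piece with index $i$ lies in the class of $Z_i$, $Z_{i+1}$ or $F$.

\medskip

{\bf Step 2.} {\em Reserving connections.} An \emph{$i$-link} is a path between two of the three
graphs $Z_i,Z_{i+1},F$, at least one of the two being a free cycle, with all its inner vertices in
$R_i$. By Lemma~\ref{regions}(c), both ends of an $i$-link initially lie on pieces with index $i$.
Whenever two of the three graphs are joined by $n$ disjoint $i$-links, fix $n$ such links, and
call them a \emph{local family at $i$}.

A \emph{chain} is a maximal sequence $Z_a,\dots,Z_b$ of consecutive free cycles such that a local
family joins $Z_i$ to $Z_{i+1}$ whenever $a\le i<b$. A chain is \emph{tied} if some local family
joins one of its cycles to $F$ or to an attached $Z_j$.

Consider a chain $Z_a,\dots,Z_b$ which is not tied. As $I_a$ is rich, there are $m$ disjoint paths
from $I_a$ to $F$. On each of them, take the subpath from the last vertex in
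$Z_a\cup\dots\cup Z_b$ to the next vertex in $F\cup Z_1\cup\dots\cup Z_r$. By
Lemma~\ref{regions}(a), this is an $i$-link for some $i$ with $a-1\le i\le b$, and we fix one such
$i$ as its index. Since the chain is maximal and not tied, fewer than $2n$ of these links have
index $a-1$, and fewer than $2n$ have index $b$. We call the others the \emph{rungs} of the chain.
There are at least $m-4n$ rungs, and each ends in $F$. Since the chain is not tied, fewer than
$2n$ rungs have any given index. By a \emph{family} we mean a local family or the set of rungs of
a chain.

For each $v\in S\cap V(W_i)$, fix a $K$-fan from $v$ to $F$, and stop each of its paths at the
first vertex in $F\cup Z_1\cup\dots\cup Z_r$. By Lemma~\ref{regions}, these paths have their inner
vertices in $R_i$, and end at $K$ distinct vertices on pieces with index $i$. Let $\varphi(z)$ be
$1/K$ times the number of all such paths, over all $i$ and $v$, which end at $z$. The total weight
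of $\varphi$ is at most $s$.

The following weightings of $V(G)$ are called \emph{protected}: the constant $1$; the weighting
$\mu$, extended by zero; the weighting $\varphi$; and, for each family, the indicator function of
the set of ends of its members.

\medskip

{\bf Step 3.} {\em Absorbing the intervals $W_i$.} We carry out the stages $i=0,1,\dots,r$ in
order. Just before an operation in stage $i$, let $\Omega$ be the vertex set of those pieces with
index $i$ which have more than one vertex. By (P1), a family with an end in $\Omega$ contains an
$h$-link of index $h$ with $|h-i|\le2$. So there are at most $15$ such local families and at most
$5$ such sets of rungs, and at most $23$ protected weightings $\omega$ have $\omega(\Omega)>0$.
Let $\nu$ be the sum of $\omega/\omega(\Omega)$ over these weightings on $\Omega$, and let $\nu$
be zero elsewhere. Its total weight is at most $23$.

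Each operation will delete a subset of $\Omega$ of $\nu$-weight at most $23/y$, and hence of
$\omega$-weight at most $23\,\omega(\Omega)/y$ for every protected $\omega$. There are at most
three operations in a stage, so by (P1) and (P3) every vertex belongs to $\Omega$ for at most $15$
operations. Let $V^*$ be the set of vertices which belong to $H$ at some time. Then at any point
in this step,
\begin{equation}\label{loss}
\mbox{the vertices deleted so far in Step 3 have $\omega$-weight at most }
\tfrac{345}{y}\,\omega(V^*)
\end{equation}
for every protected $\omega$. In particular, at least half the members of each family always have
both ends in $H$.

Stage $i$ begins with a rerouting. Let $F_i$ be the linear forest whose components are the current
pieces with index $i$. Let $S_i$ be the set of $v\in S\cap V(W_i)$ such that at least $K/2$ ends
of the shortened fan of $v$ are still in $H$. No vertex of $R_i$ has been used yet, so each vertex
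of $S_i$ has a $k$-fan to $F_i$ in the graph $G_i=G[R_i\cup V(F_i)]$. If $S_i$ is nonempty, then
by (P2) we may apply $\A(\rho,y,k)$ to $G_i,F_i,W_i,S_i$ and $\nu$. We replace $F_i$ by the
resulting rerouting. This deletes $\nu$-weight at most $23/y$, and the number of vertices of $R_i$
added to $H$ is at least
\begin{equation}\label{gain}
\rho|S_i|-\frac{|S_i|+e(F_i)}{y}.
\end{equation}
If $S_i$ is empty we do nothing, and \eqref{gain} is still a lower bound.

Next, suppose that some local family at $i$ joins two graphs whose classes are currently
different. At least $n/2$ of its members have both ends in $H$. Each of these contains a subpath
which joins two different classes and has no inner vertex in $H$. By (P3), the ends of this
subpath lie on pieces with index $i$. By (P2), at least $n/2y^2\ge y^2+1$ of the subpaths join the
same two pieces. One of these pieces lies on a cycle, since their classes differ. We perform the
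switch given by Lemma~\ref{switch}, which deletes $\nu$-weight at most $23/y$, and repeat as long
as there is such a local family. Each switch merges two of the classes of $Z_i,Z_{i+1}$ and $F$,
so there are at most two switches. This completes stage $i$.

After the last stage, all cycles of any one chain have the same class, and for a tied chain this
is the root class.

\medskip

{\bf Step 4.} {\em Absorbing the remaining cycles.} For each cycle $C$ remaining in $H$, choose a
chain $Z_a,\dots,Z_b$ whose class is $C$. This chain is not tied. For $a\le i<b$, every piece with
index $i$ lies in $C$ or in the root class. No switch in such a stage $i$ involved the root class,
since otherwise the chain would now be in the root class. Consequently, every piece with index $i$
in the root class comes from a block.

Call a block \emph{deep} if all its feet lie strictly between $I_a$ and $I_b$. A \emph{run} is the
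subpath of $F$ spanned by a maximal sequence of consecutive deep blocks on a component of $F$. A
run is followed either by no block, or by a block near $I_a$ or $I_b$. So by
Lemma~\ref{blocks}(b) there are $O(x)\le y$ runs. A block which has an index $i$ with $a\le i<b$
and is not deep is also near $I_a$ or $I_b$, so there are $O(x)$ such blocks.

Every terminal of a path $\sigma_j$ has a foot in $I_j$, where $j<a$ or $j>b$, so no $\sigma_j$
meets a run. All indices $i$ of a deep block satisfy $a\le i<b$, so a deep block never took part
in a switch. Thus each run has changed only by the rerouting of its blocks, and is now a subpath
of a path component of $H$.

At least $(m-4n)/2$ rungs of the chain have both ends in $H$. Shorten each of them to the subpath
from its last vertex on $C$ to its next vertex in $H$. If the rung has index $i$, then this
subpath ends on a piece with index $i$ in the root class. A block with one vertex receives at most
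one shortened rung. Any other block has at most three indices, so the pieces coming from it
receive fewer than $6n$ shortened rungs. Therefore at least
\[ \tfrac12(m-4n)-O(x)\cdot6n\ \ge\ \tfrac13y^6 \]
shortened rungs end on runs, and at least $y^2+1$ of them end on the same run $Y'$.

Let $Y$ be $C$ with one edge removed. Apply Lemma~\ref{switch} to $Y$ and $Y'$, using the sum of
the weightings $1$ and $\mu$, each scaled to have total weight $1$ on $Y\cup Y'$. Here we omit
$\mu$ if it vanishes on $Y\cup Y'$. The resulting switch merges $C$ into a path component of $H$,
and deletes at most a $2/y$ fraction of both $|Y\cup Y'|$ and $\mu(Y\cup Y')$.

Different cycles $C$ use disjoint runs and disjoint sets $R_i$, so all these switches can be
performed together. They delete at most $2|V^*|/y$ vertices, of $\mu$-weight at most $2s/y$. No
cycle of $H$ contained a vertex of $F$, so the final graph $H$ is a rerouting $F'$ of $F$.

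\medskip

{\bf Step 5.} {\em Verifying~\eqref{goal}.} By Step 1, \eqref{loss} and Step 4,
\[ \mu(V(F)\setminus V(F'))\le\frac{s}{2x}+\frac{347s}{y}\le\frac sx. \]

Let $X=V^*\setminus V(F)$. Since $|X|\ge|I_1|\ge m\ge x$, we have
$|V^*|\le|X|+e(F)+x\le2|X|+e(F)$. Let $s_0=w(I_1)+\dots+w(I_r)\ge s/16$. Each vertex of
$(S\cap V(W_i))\setminus S_i$ accounts for more than $\frac12$ of deleted $\varphi$-weight. So
\eqref{loss} gives $\sum_i|S_i|\ge s-s_0-690s/y$. Also $\sum_ie(F_i)\le15|V^*|$, since $e(F_i)$ is
at most the size of the corresponding set $\Omega$. The set $X$ contains the intervals $I_j$ and
the vertices counted in~\eqref{gain}, and therefore
\[ |X|\ \ge\ s_0+\rho(s-s_0)-\frac{691s+15|V^*|}{y}
\ \ge\ \rho's-O\Bigl(\frac{s+e(F)+|X|}{y}\Bigr). \]
By~\eqref{loss} and Step 4, at most $347|V^*|/y$ vertices of $X$ are missing from $F'$. Hence
\[ |V(F')\setminus V(F)|\ \ge\ \Bigl(1-\frac{694}{y}\Bigr)|X|-\frac{347e(F)}{y}
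\ \ge\ \rho's-O\Bigl(\frac{s+e(F)}{y}\Bigr). \]
As $y=Dx$ and $D$ is large, this gives the second inequality in~\eqref{goal}. This proves the
Claim, and with it Theorem~\ref{reroute}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

Let $\beta$ be as in Theorem~\ref{reroute}, let $\gamma=1/(3\beta)$, and let
$x=\lfloor(k/2)^{1/\beta}\rfloor$, where $k$ is large. By Menger's theorem, if $F$ is a subgraph
of a $k$-connected graph $G$ and $|F|\ge k/2$, then every vertex outside $F$ has an
$x^\beta$-fan to $F$.

Let $P$ be a longest path in $G$. The first vertex of $P$ has at least $k$ neighbors, all of them
on $P$. So $P$ has an initial subpath $T$ with at least $k+1$ vertices whose ends are adjacent. If
$T=P$, then $c(G)=p(G)$. Otherwise, apply Theorem~\ref{reroute} with $F=T$ and $J=P-V(T)$. We
obtain a path with the same ends as $T$ and with at least $(1-\frac2x)p(G)\ge3$ vertices. Since
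its ends are adjacent,
\begin{equation}\label{cycle}
c(G)\ge(1-\tfrac2x)\,p(G).
\end{equation}
For large $k$ we have $2/x\le k^{-\gamma}$, and the theorem follows. \qed

\section{Proof of Theorem \ref{ends}}\label{sec:ends}

Let $\gamma$ and $x$ be as in Section~\ref{sec:main}, and let $q\le k^\gamma\le x$ be the number
of components of $L$. Suppose that $q\ge2$ and $|L|>k$. Let $J$ be a smallest component of $L$,
and let $F=L-V(J)$, so that $|F|\ge k/2$. Theorem~\ref{reroute} gives a linear forest with $q-1$
components and at least $(1-\frac2x)|L|$ vertices. Repeat this until the forest is a path or has
at most $k$ vertices. Since $p(G)>k$, in both cases $p(G)\ge(1-\frac2x)^{q-1}|L|$. By
\eqref{cycle}, a longest cycle $C$ of $G$ satisfies $|C|\ge(1-\frac2x)^q|L|$. Also $|C|>k$, as $G$
has minimum degree at least $k$.

Let $u$ and $v$ be distinct vertices. By Menger's theorem there are two disjoint paths, possibly
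trivial, from $\{u,v\}$ to $C$, each meeting $C$ only in its last vertex. Together with a longer
arc of $C$ between their last vertices, they form a path $T$ from $u$ to $v$ with $|T|\ge k/2$.
The graph $C-V(T)$ is a path or is empty. Applying Theorem~\ref{reroute} to $T$ and $C-V(T)$ in
the first case, and keeping $T$ in the second, we get a path from $u$ to $v$ with at least
\[ (1-\tfrac2x)|C|\ge(1-\tfrac2x)^{q+1}|L|\ge\Bigl(1-\frac{2(q+1)}{x}\Bigr)|L| \]
vertices. Since $q\le k^\gamma$ and $x=\lfloor(k/2)^{3\gamma}\rfloor$, this is at least
$(1-k^{-\gamma})|L|$ for large $k$. \qed

\section{Concluding remarks}

$\bullet$ The exponent $\gamma$ given by our proof is very small, and for small $k$ the bounds of
Bondy and Locke~\cite{BL,L} are better than ours. The loss arises because the Claim is applied
about $\log x$ times, and each application multiplies $x$ by $D$. We expect that the example after
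Theorem~\ref{main} gives the true order of the error term.

\begin{conj}
There is an absolute constant $c_0$ such that every $k$-connected graph $G$ with $k\ge3$ satisfies
$c(G)\ge(1-c_0/k)\,p(G)$.
\end{conj}

$\bullet$ If $K_k$ is joined to $k+q$ large disjoint cliques of equal order, then the resulting
graph is spanned by $q$ disjoint paths, while a single path meets at most $k+1$ of the cliques. So
a path with $(1-o(1))|L|$ vertices, as in Theorem~\ref{ends}, can be guaranteed only when $L$ has
$o(k)$ components. It would be interesting to know whether this condition is also sufficient.

\end{document}
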